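\documentclass[12pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spg}{Sp}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\tp}{\mathsf{T}}

\title[Nonvanishing Fourier coefficients at primes]
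{Nonvanishing at primes for half-integral weight and Siegel modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11F30, 11F37; Secondary 11F46, 11F67, 11F80}
\keywords{Half-integral weight, Siegel modular forms, prime discriminants,
quadratic twists, Galois representations}

\begin{document}

\begin{abstract}
Suppose that a modular form of half-integral weight has one nonzero Fourier
coefficient whose index is coprime to the level and is not a square.  We prove
that its $p$-th coefficient is nonzero for $\gg X/\log X$ primes $p\in(X,2X]$.
We deduce that Siegel modular forms of full level, degree $n$ and weight at
least $\lfloor n/2\rfloor+2$ are determined by their coefficients of prime
discriminant.  Results of this kind were obtained in odd degree by B\"ocherer
and Das, while the case of even degree, including degree two, was open.  We
also show that every newform of even weight and trivial character has nonzero
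central value in a positive proportion of its prime quadratic twists.  All the
results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

For an integer $k\ge0$, a positive multiple $M$ of $4$ and a Dirichlet
character $\psi$ modulo $M$, let
\[
  g(\tau)=\sum_{m\ge0}c(m)q^m,\qquad q=\e(\tau)=e^{2\pi i\tau},
\]
belong to the space $\calM_{k+1/2}(M,\psi)$ of modular forms of weight $k+1/2$
and character $\psi$ on $\Gamma_0(M)$.  The Hecke operators on this space do
not relate coefficients in different square classes, and it is a basic problem
to decide whether $c(p)\ne0$ for infinitely many primes $p$.

For eigenforms, Waldspurger's theorem \cite{W81} turns this into a question
about central values of quadratic twists by primes.  Hoffstein and Luo
\cite{HL} used a sieve to find nonvanishing twists with a bounded number of
prime factors; see Hua \cite{Hua} for recent work on almost-prime twists.  Ono
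and Skinner \cite{OS} used congruences modulo $2$ to find $\gg X/\log X$
nonvanishing twists up to $X$.  The number of prime factors in their argument
depends on the form, and they reach primes in individual cases by computation.
For work on prime twists under the generalized Riemann hypothesis, see Gao and
Zhao \cite{GZ} and Dong and Li \cite{DL}.

For forms which are not eigenforms, the problem arises in the theory of Siegel
modular forms.  Such a form of degree $n$ has an expansion
$F(Z)=\sum_Ta_F(T)\e(\tr TZ)$ over half-integral symmetric matrices $T\ge0$,
and the discriminant of $T$ is the integer
\[
  d(T)=
  \begin{cases}
    \det(2T) & \text{if $n$ is even},\\
    \frac12\det(2T) & \text{if $n$ is odd}.
  \end{cases}
\]
Saha \cite[Theorem~1]{Saha} proved that cusp forms of degree two and full level
are determined by the coefficients with $d(T)$ odd and square-free.  B\"ocherer
and Das \cite[Theorems~1.1 and~5.1]{BD} extended this to every degree, under a
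condition on the weight, and showed that prime values of $d(T)$ suffice for
cusp forms of \emph{odd} degree.  Their result on primes has since been carried
over to forms with level \cite{AD,Wash}, and most recently the weight condition
has been removed \cite{PD}.  All these results on primes are confined to odd
degree, since in even degree one is led to forms of half-integral weight.

We settle the problem in half-integral weight as follows.  For integers $m,m'$
coprime to $M$, write $m\sim_Mm'$ if $m/m'$ is a square in $\Z_\ell$ for every
prime $\ell\mid M$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $g=\sum c(m)q^m\in\calM_{k+1/2}(M,\psi)$, and suppose that $c(m_0)\ne0$ for
some $m_0\ge1$ coprime to $M$.  If $k\le1$, suppose also that $m_0$ is not a
square.  Then, for all sufficiently large $X$,
\[
  \#\{X<p\le2X:\ p\sim_Mm_0,\ c(p)\ne0\}\gg_g\frac X{\log X}.
\]
\end{theorem}

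The hypotheses are necessary, since any prime counted here is an admissible
$m_0$.  The first consequence covers Siegel modular forms of even degree.  The
meaning of the weight condition for vector-valued forms is recalled in
Section~\ref{sec:inputs}.

\begin{theorem}[Prime discriminants]\label{thm:siegel}
Let $n\ge1$, and let $F\ne0$ be a scalar-valued or vector-valued Siegel modular
form for $\Spg_{2n}(\Z)$, not necessarily cuspidal, of weight at least
$\lfloor n/2\rfloor+2$.  Then, for all sufficiently large $X$,
\[
  \#\{X<p\le2X:\ a_F(T)\ne0\text{ for some $T$ with }d(T)=p\}
  \gg_F\frac X{\log X}.
\]
\end{theorem}

In degree two the weight condition holds for every nonconstant scalar-valued
form.  In general it cannot be weakened to $\lfloor n/2\rfloor+1$.  Indeed,
Freitag's theta series of the Leech lattice with the determinant as harmonic
coefficient \cite{Fr} is a nonzero form of degree $24$ and weight $13$, and
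$d(T)$ is a square throughout its support.

The second consequence concerns $L$-functions, which we normalize to have
centre $1/2$.

\begin{theorem}[Prime quadratic twists]\label{thm:twists}
Let $f$ be a newform of any even weight, of level $N$ and with trivial
character.  Let $d_0$ be a fundamental discriminant coprime to $2N$ such that
$f\otimes\chi_{d_0}$ has root number $+1$, and let $s=\pm1$ be the sign of
$d_0$.  Then, for all sufficiently large $X$,
\[
  \#\{X<p\le2X:\ sp\sim_{4N}d_0,\ L(1/2,f\otimes\chi_{sp})\ne0\}
  \gg_f\frac X{\log X}.
\]
\end{theorem}

A suitable $d_0$ always exists.  If $f$ has root number $\eps_f$, then the
twist has root number $\eps_f\chi_{d_0}(-N)$, so one may take
$d_0\equiv1\pmod{8N}$ of sign $\eps_f$.

The proof of Theorem~\ref{thm:main} rests on two earlier ideas.  The first,
used by Ono and Skinner \cite{OS}, is that multiplication by
$\theta=1+2\sum_{j\ge1}q^{j^2}$ makes the weight integral and does not change
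the coefficients modulo $2$.  The second is Bella\"iche's theorem
\cite[Theorem~I]{Bel} that a form of integral weight modulo $2$, supported on
integers coprime to the level, is nonzero at a positive proportion of the
primes unless it is supported on squares.

That exception does occur for forms of half-integral weight, because the
coefficients of least $2$-adic valuation may all have square index.  Our
observation is that it disappears if one first restricts $g$ to a quadratic
class containing no squares, and only then normalizes at $2$.  The restriction
is again a modular form, and its coefficient of least valuation has non-square
index, however large this valuation may be.  Theorem~\ref{thm:siegel} then
follows by the induction on the degree introduced by B\"ocherer and Das
\cite{BD}, which we run with prime discriminants at every step.
Theorem~\ref{thm:twists} follows from Waldspurger's correspondence.

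Section~\ref{sec:inputs} collects the results that we quote.
Section~\ref{sec:trace} proves Theorem~\ref{thm:main} and deduces
Theorem~\ref{thm:twists}.  Section~\ref{sec:jacobi} treats Jacobi forms whose
index has prime discriminant, and Section~\ref{sec:induction} completes the
proof of Theorem~\ref{thm:siegel}.

\section{Notation and standard inputs}\label{sec:inputs}

The letters $p$ and $\ell$ denote primes.  A statement holds for \emph{a
positive proportion of the primes} if it holds for $\gg X/\log X$ primes in
$(X,2X]$ once $X$ is large.  For positive $w\in\frac12\Z$ we write
$\calM_w(M,\psi)$ for the space of holomorphic modular forms of weight $w$ and
character $\psi$ on $\Gamma_0(M)$.  When $w\notin\Z$ we require $4\mid M$ and
follow Shimura's definition \cite{Sh}.  The $m$-th Fourier coefficient of a
form $G$ is $a_m(G)$.  For $a\in\Q^\times$, we denote by $\chi_a$ the character
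attached to $\Q(\sqrt a)$.

Let $(\rho,V)$ be a finite-dimensional rational representation of
$\GL_n(\CC)$.  A Siegel modular form of degree $n$ and type $\rho$ is a
holomorphic $V$-valued function $F$ on the Siegel upper half-space such that
\[
  F(\gamma Z)=\rho(CZ+D)F(Z),\qquad
  \gamma=\begin{pmatrix}*&*\\C&D\end{pmatrix}\in\Spg_{2n}(\Z),
\]
and whose Fourier expansion is supported on $T\ge0$.  It has \emph{weight at
least $k$} if $\det^{-k}\otimes\rho$ is a polynomial representation.
Scalar-valued forms of weight $k$ correspond to $\rho=\det^k$.

The four propositions below are known.  We state them in the form in which they
will be applied.

\begin{proposition}[Restriction and rationality]\label{prop:basic}
Let $g=\sum c(m)q^m$ belong to $\calM_w(M,\psi)$.
\begin{enumerate}
\item[(a)] Suppose that $w\notin\Z$, that $M\mid R$ and that $(m_0,R)=1$.  Then
\[
  \sum_{\substack{(m,R)=1\\ m\sim_Rm_0}}c(m)q^m\in\calM_w(M',\psi)
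\]
for a multiple $M'$ of $M$ having the same prime factors as $R$.
\item[(b)] If $c(m_0)\ne0$, there is $h\in\calM_w(M,\psi)$, with coefficients in
the ring of integers of a number field, such that $a_{m_0}(h)\ne0$ and such
that $a_m(h)=0$ whenever $c(m)=0$.
\item[(c)] If $w\notin\Z$, $w\ge5/2$ and $g\ne0$, then $c(m)\ne0$ for some $m$
which is not a square.
\end{enumerate}
\end{proposition}

\begin{proof}
The series in (a) is a linear combination of the twists of $g$ by the real
characters modulo $2R$, so (a) follows from \cite[Lemma~3.6]{Sh} and
\cite[Lemma~4]{SS}.

The space $\calM_w(M,\psi)$ has a basis with coefficients in the ring of
integers of a number field $K_0$.  This is classical for $w\in\Z$, and is
\cite[Lemma~8]{SS} otherwise.  Hence $g=\sum_iz_ih_i$, where the $z_i\in\CC$
are linearly independent over $K_0$ and the forms $h_i$ have integral
coefficients in $K_0$.  Then $c(m)=0$ if and only if $a_m(h_i)=0$ for all $i$,
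and one of the $h_i$ satisfies (b).

Part (c) is a special case of Vign\'eras's theorem that a nonzero form of
half-integral weight supported on finitely many square classes has weight $1/2$
or $3/2$; see \cite{Vig,Br}.
\end{proof}

Let $\calG_M$ be the Galois group of the maximal extension of $\Q$ unramified
outside $M$ and $\infty$.

\begin{proposition}[Deligne's representations]\label{prop:galois}
Let $w\ge2$ be an integer, let $G\in\calM_w(M,\eps)$ have coefficients in a
number field, and let $\ell\mid M$.  Fix an embedding
$\overline\Q\subset\overline\Q_\ell$.  There are a finite extension $E$ of
$\Q_\ell$, finitely many $b_j\in E$, and $E$-valued multiplicative functions
$\lambda_j$ on the positive integers coprime to $M$, such that
\begin{align}
  a_m(G)&=\sum_jb_j\lambda_j(m)&&((m,M)=1),\label{eq:eigen}\\
  \lambda_j(p^{r+1})&=\lambda_j(p)\lambda_j(p^r)
     -\eps(p)p^{w-1}\lambda_j(p^{r-1})&&(p\nmid M,\ r\ge1).\label{eq:hecke}
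\end{align}
Moreover, there are continuous representations
$\varrho_j\colon\calG_M\to\GL_2(E)$ with
\[
  \tr\varrho_j(\Frob_p)=\lambda_j(p),\qquad
  \det\varrho_j(\Frob_p)=\eps(p)p^{w-1}\qquad(p\nmid M).
\]
\end{proposition}

\begin{proof}
The Hecke operators $T_m$ with $(m,M)=1$ are simultaneously diagonalizable over
$\overline\Q$.  Write $G=\sum_jG_j$ with $T_mG_j=\lambda_j(m)G_j$, and put
$b_j=a_1(G_j)$.  Since $a_m(G_j)=a_1(T_mG_j)$, we obtain \eqref{eq:eigen}, and
\eqref{eq:hecke} is the Hecke relation.  The representations are given by
Deligne's theorem \cite[Th\'eor\`eme~6.1]{DS}.  For an Eisenstein series,
$\varrho_j$ is a sum of two characters.
\end{proof}

\begin{proposition}[Waldspurger's correspondence]\label{prop:wald}
Let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A_\Q)$,
unramified at the primes not dividing $2N$, with $\pi_\infty$ the discrete
series of weight $2k\ge2$.  Suppose that $L(1/2,\pi\otimes\chi_u)\ne0$ for a
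positive integer $u$ coprime to $2N$.  Then there is a cusp form
$g=\sum c(m)q^m$ in some $\calM_{k+1/2}(M,\psi)$, where $M$ has the same prime
factors as $2N$, such that
\begin{enumerate}
\item[(a)] $c(m_0)\ne0$ for some $m_0\in u\Q^{\times2}$ coprime to $M$;
\item[(b)] $c(m)\ne0$ implies $L(1/2,\pi\otimes\chi_m)\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Waldspurger's results \cite{W80,W91}, which are summarized in
\cite[Theorems~3.1--3.2]{BM}.  Let $\Psi_a$ be the character of $\A_\Q/\Q$ with
archimedean component $x\mapsto\e(ax)$.  Since the central value is nonzero,
the theta lift $\sigma=\Theta(\pi\otimes\chi_u,\Psi_u)$ is a nonzero
irreducible cuspidal representation of the metaplectic cover of $\SL_2(\A_\Q)$,
and it has a nonzero $\Psi_u$-Fourier coefficient.  If it has a nonzero
$\Psi_m$-Fourier coefficient, then $L(1/2,\pi\otimes\chi_m)\ne0$.  For
$p\nmid2N$ the component $\sigma_p$ is isomorphic to
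$\Theta(\pi_p,\Psi_{1,p})$ and is unramified.  The component $\sigma_\infty$ is
the holomorphic discrete series of weight $k+1/2$.

It remains to choose a pure tensor in $\sigma$.  Take the lowest weight vector
at $\infty$ and the spherical vector at each $p\nmid2N$.  At $p\mid2N$, take a
vector on which the local $\Psi_u$-Whittaker functional is nonzero.  Average it
over the upper unipotent subgroup of $\SL_2(\Z_p)$, which does not change the
value of the functional.  Then project it to an eigenspace for the inverse
image of the diagonal subgroup of $\SL_2(\Z_p)$, a compact abelian group,
keeping the functional nonzero.  By the usual dictionary \cite[\S III]{W81},
the resulting tensor is a cusp form $g$ of the required weight and level, and
it satisfies (b).

For $p\nmid2N$, the Iwasawa decomposition shows that the Whittaker function of
the spherical vector is nonzero at some $\diag(y_p,y_p^{-1})$ with
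$y_p\in p^\Z$, and we can take $y_p=1$ for almost all $p$.  The number
$y=\prod y_p$ is positive and is a unit at each $p\mid2N$.  Thus the global
Whittaker function is nonzero at $\diag(y,y^{-1})$.  This says that
$c(uy^2)\ne0$, which is (a).
\end{proof}

Finally, let $n\ge2$ and let $S$ be a positive definite half-integral matrix of
size $n-1$.  Put
\[
  \calD=\Z^{n-1}/2S\Z^{n-1},\qquad
  \langle r,r'\rangle=r^\tp(2S)^{-1}r',\qquad
  Q(r)=\tfrac12\langle r,r\rangle .
\]
Modulo $1$, both $Q$ and the pairing are defined on $\calD$, and the pairing is
nondegenerate.  Put $L=4d(S)$ if $n$ is even, and $L=d(S)$ if $n$ is odd.  For
$t\in\Z$ and $r\in\Z^{n-1}$ we have
\begin{equation}\label{eq:disc}
  d\begin{pmatrix}t&r^\tp/2\\r/2&S\end{pmatrix}=L\bigl(t-Q(r)\bigr).
\end{equation}
In particular $LQ(r)\in\Z$ for all $r$, and so $L\calD=0$.

\begin{proposition}[Theta decomposition]\label{prop:theta}
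Let $\phi=\sum_{t,r}c(t,r)\e(t\tau+r^\tp z)$ be a scalar-valued Jacobi form for
$\SL_2(\Z)$ of weight $\kappa$ and index $S$, with $w=\kappa-(n-1)/2>0$.  Then
\[
  h_r(\tau)=\sum_{t\ge Q(r)}c(t,r)q^{t-Q(r)}
\]
depends only on the class of $r$ in $\calD$.  For a constant $\xi\ne0$,
\begin{equation}\label{eq:weil}
\begin{split}
  h_r(\tau+1)&=\e(-Q(r))h_r(\tau),\\
  h_r(-1/\tau)&=\xi\tau^w\sum_{r'\in\calD}\e(\langle r,r'\rangle)h_{r'}(\tau).
\end{split}
\end{equation}
For every $r\in\calD$ and every Dirichlet character $\eta$ modulo $L$, the
function
\begin{equation}\label{eq:geta}
  g_{r,\eta}(\tau)=\sum_{a\bmod L}\eta(a)h_{ar}(L\tau)
\end{equation}
belongs to $\calM_w(L^2,\psi)$ for some character $\psi$.
\end{proposition}

\begin{proof}
The vector $(h_r)$ is a holomorphic modular form of weight $w$ for the dual of
the Weil representation of $(\calD,Q)$; see \cite[\S5]{EZ} and
\cite[\S3]{Zie}.  This gives \eqref{eq:weil}.  Conjugation by $\diag(L,1)$
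takes $\gamma\in\Gamma_0(L^2)$ to a matrix whose off-diagonal entries are both
divisible by $L$.  By \cite[Theorem~5.4]{Bor}, $\gamma$ therefore sends
$h_r(L\tau)$ to $\chi(\alpha)h_{\alpha r}(L\tau)$.  Here $\alpha$ is the upper
left entry of $\gamma$, $\chi$ is a fixed real character, and the theta
multiplier is used when $w\notin\Z$.  The last assertion follows on summing
against $\eta$.
\end{proof}

\section{The trace identity and the passage to primes}\label{sec:trace}

We begin in integral weight.  The next lemma is a version of
\cite[Theorem~I]{Bel} which allows a character.  We give the proof in full.

\begin{lemma}[Primes control the valuation]\label{lem:primes}
In the setting of Proposition~\ref{prop:galois}, let $|\cdot|$ be the
$\ell$-adic absolute value on $E$, and put $\mu=\sup_{p\nmid M}|a_p(G)|$.  Let
$m\ge1$ be coprime to $M$.
\begin{enumerate}
\item[(a)] If $m$ is not a square, then $|a_m(G)|\le\mu$.
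\item[(b)] In all cases, $|2a_m(G)|\le\mu$.
\item[(c)] If $\mu>0$, then $|a_p(G)|=\mu$ for a positive proportion of the
primes.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t_j=\tr\varrho_j$ and $\Phi=\sum_jb_jt_j$.  This is a continuous class
function on the compact group $\calG_M$, and $\Phi(\Frob_p)=a_p(G)$.  Frobenius
elements are dense, so
\[
  \max_{x\in\calG_M}|\Phi(x)|=\mu.
\]
If $\mu>0$, the set on which the maximum is attained is nonempty, open, closed
and stable under conjugation.  It is therefore the inverse image of a nonempty
union of conjugacy classes in a finite quotient of $\calG_M$.  Chebotarev's
theorem gives (c).

Again by density, $\delta=\det\varrho_j$ is independent of $j$, and
$|\delta(y)|=1$ for every $y$.  The Cayley--Hamilton theorem gives
$\varrho_j(y)+\delta(y)\varrho_j(y)^{-1}=t_j(y)$, whence
\begin{equation}\label{eq:trace}
  t_j(x)t_j(y)=t_j(xy)+\delta(y)t_j(xy^{-1}).
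\end{equation}
This identity shortens a product of traces by one factor, with coefficients
that do not depend on $j$.  By induction and the ultrametric inequality,
\begin{equation}\label{eq:products}
  \Bigl|\sum_jb_jt_j(x_1)\cdots t_j(x_r)\Bigr|\le\mu
  \qquad(r\ge1,\ x_1,\dots,x_r\in\calG_M).
\end{equation}

By \eqref{eq:hecke} and multiplicativity, $\lambda_j(m)$ is a polynomial in the
numbers $\lambda_j(p)=t_j(\Frob_p)$ with $p\mid m$.  This polynomial has
integral coefficients and is the same for all $j$.  If $r$ is odd, then
\eqref{eq:hecke} shows that $\lambda_j(p^r)$ is an odd polynomial in
$\lambda_j(p)$.  Hence the polynomial for $\lambda_j(m)$ has no constant term
when $m$ is not a square, and (a) follows from \eqref{eq:eigen} and
\eqref{eq:products}.  In general the constant term contributes an integral
multiple of $\sum_jb_j=\Phi(1)/2$.  This gives (b).
\end{proof}

The following consequence will be needed in odd degree; compare
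\cite[Lemma~5.2]{BD}.

\begin{lemma}[Integral weight]\label{lem:integral}
Let $w\ge2$ be an integer and let $G\in\calM_w(M,\eps)$.  If $a_{m_0}(G)\ne0$
for some $m_0\ge1$ coprime to $M$, then $a_p(G)\ne0$ for a positive proportion
of the primes.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:basic}(b) we may assume that $G$ has coefficients in a
number field.  Choose a prime $\ell\nmid m_0$ and regard $G$ as a form of level
$M\ell$.  Lemma~\ref{lem:primes}(b) gives $\mu>0$, and
Lemma~\ref{lem:primes}(c) applies.
\end{proof}

In half-integral weight we have only a congruence modulo $2$ at our disposal,
so the factor $2$ in Lemma~\ref{lem:primes}(b) cannot be afforded.  This is why
the squares must be removed first.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $m_0$ is not a square.  Indeed, if $k\ge2$, the restriction
of $g$ to the indices $m\sim_Mm_0$ is a nonzero modular form by
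Proposition~\ref{prop:basic}(a).  By Proposition~\ref{prop:basic}(c) it has a
nonzero coefficient of non-square index, and we replace $m_0$ by this index.

Choose a prime $\ell_0\nmid Mm_0$ modulo which $m_0$ is a quadratic
non-residue, and put $R=M\ell_0$.  Apply parts (a) and (b) of
Proposition~\ref{prop:basic} in turn.  We obtain an integer $M'$ with the same
prime factors as $R$, and a nonzero form $h\in\calM_{k+1/2}(M',\psi)$ with
integral coefficients in a number field, such that
\begin{equation}\label{eq:support}
  a_m(h)\ne0\quad\Longrightarrow\quad
  c(m)\ne0,\quad(m,M')=1,\quad m\sim_Rm_0 .
\end{equation}
Every such $m$ is a non-residue modulo $\ell_0$, and so is not a square.

Put $G=h\theta^5$.  Since $\theta^2$ has weight $1$ and character $\chi_{-4}$,
\[
  G\in\calM_{k+3}\bigl(M',\psi\chi_{-4}^{k+3}\bigr).
\]
We apply Lemma~\ref{lem:primes} to $G$ with $\ell=2$.  The coefficients of $h$
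are integral and the valuation is discrete, so the maximum
\[
  B=\max_m|a_m(h)|
\]
exists and is positive.  As $\theta^5\in1+2\Z[[q]]$, we have
\[
  |a_m(G)-a_m(h)|\le|2|B<B\qquad\text{for all }m.
\]
Thus $|a_m(G)|\le B$ for all $m$, and
\begin{equation}\label{eq:same}
  |a_m(G)|=B\quad\Longleftrightarrow\quad|a_m(h)|=B.
\end{equation}

Take $m_1$ with $|a_{m_1}(h)|=B$.  By \eqref{eq:support}, $m_1$ is coprime to
$M'$ and is not a square.  Lemma~\ref{lem:primes}(a) and \eqref{eq:same} give
\[
  B=|a_{m_1}(G)|\le\mu\le B .
\]
Hence $\mu=B>0$.  By Lemma~\ref{lem:primes}(c) and \eqref{eq:same}, we have
$|a_p(h)|=B$ for a positive proportion of the primes.  By \eqref{eq:support},
each of these primes satisfies $c(p)\ne0$ and $p\sim_Mm_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twists}]
By Friedberg and Hoffstein \cite[Theorem~B]{FH}, the assumption on the root
number implies that $L(1/2,f\otimes\chi_{d_1})\ne0$ for infinitely many
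fundamental discriminants $d_1$ such that $\chi_{d_1}$ and $\chi_{d_0}$ have
the same local components at $\infty$ and at the primes dividing $2N$.  Fix one
with $|d_1|>1$.  It is square-free, coprime to $2N$ and of sign $s$, and
$d_1\sim_{4N}d_0$.

Let $\pi_f$ be the automorphic representation generated by $f$.  Apply
Proposition~\ref{prop:wald} with $\pi=\pi_f\otimes\chi_s$ and $u=|d_1|$.  The
index $m_0$ in part (a) is not a square, and $m_0\sim_Mu$.  By
Theorem~\ref{thm:main}, a positive proportion of the primes satisfy $p\sim_Mu$
and $c(p)\ne0$.  For these primes $sp\sim_{4N}d_0$, and part (b) gives
\[
  L(1/2,f\otimes\chi_{sp})=L(1/2,\pi\otimes\chi_p)\ne0.\qedhere
\]
\end{proof}

\section{The primitive theta component and Jacobi forms}\label{sec:jacobi}

We keep the notation of Proposition~\ref{prop:theta}.  To apply the results of
Section~\ref{sec:trace} to the forms \eqref{eq:geta}, we need a nonzero
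coefficient whose index is coprime to $L$.  B\"ocherer and Das \cite{BD} treat
this point for odd square-free $d(S)$.  For prime $d(S)$ there is a short
direct argument.

\begin{lemma}[A primitive theta component]\label{lem:primitive}
Suppose that $\phi\ne0$ and that $d(S)=\ell$ is an odd prime.  Then $h_r\ne0$
for some $r$ such that $LQ(r)$ is coprime to $L$.
\end{lemma}

\begin{proof}
Let $U\subset\CC^{\calD}$ be the span of the vectors $(h_r(\tau))_{r\in\calD}$
as $\tau$ varies.  Then $U\ne0$.  By \eqref{eq:weil}, $U$ is stable under
multiplication by the function $\e(-Q(r))$ and under the Fourier transform on
$\calD$.

Suppose that $n$ is odd.  Then $\#\calD=L=\ell$, and nondegeneracy shows that
$Q(r)$ has exact denominator $\ell$ for every $r\ne0$.  If the lemma failed,
$U$ would be spanned by the indicator function of $0$.  This is impossible,
since the Fourier transform of that function vanishes nowhere.

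Suppose that $n$ is even.  Then $L=4\ell$, and $\calD$ is the orthogonal sum of
a group $\{0,r_2\}$ of order $2$ and a group $\calD'$ of order $\ell$.  By
nondegeneracy, $Q(r_2)\equiv\pm1/4\pmod1$, and $Q(r')$ has exact denominator
$\ell$ for $r'\in\calD'\setminus\{0\}$.  For these $r'$, therefore,
$Q(r_2+r')$ has exact denominator $L$.  Assume that every vector in $U$
vanishes at all these points $r_2+r'$.

The function $\e(-Q(r))^\ell$ equals $1$ on $\calD'$ and equals a constant
$\pm i$ on $r_2+\calD'$.  Hence $U=U_0\oplus U_1$, where $U_0$ and $U_1$
consist of the vectors of $U$ supported on $\calD'$ and on $r_2+\calD'$,
respectively.  By our assumption, a nonzero vector in $U_1$ would be supported
at the single point $r_2$.  Its Fourier transform would then lie in $U$ and
vanish nowhere, contrary to the same assumption.  So $U=U_0$.  The Fourier
transform of a vector in $U_0$ is invariant under translation by $r_2$.  It
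also lies in $U_0$, and so it is zero.  Thus $U=0$, a contradiction.
\end{proof}

\begin{proposition}[Prime discriminants for Jacobi forms]\label{prop:jacobi}
Suppose that $\phi\ne0$, that $d(S)$ is an odd prime, and that
$\kappa\ge\lfloor n/2\rfloor+2$.  Then, for a positive proportion of the primes
$p$, there is a pair $(t,r)$ with
\[
  c(t,r)\ne0,\qquad L\bigl(t-Q(r)\bigr)=p.
\]
\end{proposition}

\begin{proof}
Take $r$ as in Lemma~\ref{lem:primitive}.  The function $h_r(L\tau)$ is the
average of the forms $g_{r,\eta}$ over $\eta$, so some $g=g_{r,\eta}$ is
nonzero.  Every exponent occurring in $g$ is congruent modulo $L$ to
$-a^2LQ(r)$ for some $a$ coprime to $L$.  It is therefore positive and coprime
to the level $L^2$.

If $n$ is odd, the weight $w=\kappa-(n-1)/2$ is an integer with $w\ge2$, and
Lemma~\ref{lem:integral} applies to $g$.  If $n$ is even, then $w\notin\Z$ and
$w\ge5/2$, and Theorem~\ref{thm:main} applies.  In both cases $a_p(g)\ne0$ for
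a positive proportion of the primes.  For each of them, $q^p$ occurs in one of
the series $h_{ar}(L\tau)$, as required.
\end{proof}

\section{Closing the induction}\label{sec:induction}

We prove Theorem~\ref{thm:siegel} by induction on $n$, for all types $\rho$ at
once.  The two reductions below follow B\"ocherer and Das \cite{BD}.  Put
$k=\lfloor n/2\rfloor+2$.

If $n=1$, some component of $F$ is a nonzero elliptic modular form of level one
and weight at least $2$.  It is not constant, and Lemma~\ref{lem:integral}
applies with $M=1$.

Let $n\ge2$, and write
\[
  Z=\begin{pmatrix}\tau&z^\tp\\z&W\end{pmatrix},\qquad
  F(\tau,z,W)=\sum_{S\ge0}\phi_S(\tau,z)\e(\tr SW),
\]
where $W$ and $S$ have size $n-1$ and
\begin{equation}\label{eq:FJ}
  \phi_S(\tau,z)=\sum_{t,r}
  a_F\begin{pmatrix}t&r^\tp/2\\r/2&S\end{pmatrix}\e(t\tau+r^\tp z).
\end{equation}

We first find a matrix $S$ of odd prime discriminant with $\phi_S\ne0$.  Let
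$F_\nu(\tau,z,W)$ be the nonzero homogeneous term of least degree $\nu$ in the
Taylor expansion of $F$ at $z=0$.  Let $\gamma\in\Spg_{2n-2}(\Z)$ have lower
blocks $C,D$, and put $J=CW+D$.  The transformation law of $F$ under the image
of $\gamma$ in $\Spg_{2n}(\Z)$ reads
\[
  F\bigl(\tau-z^\tp J^{-1}Cz,\,(J^\tp)^{-1}z,\,\gamma W\bigr)
  =\rho\begin{pmatrix}1&0\\Cz&J\end{pmatrix}F(\tau,z,W).
\]
Comparing the terms of degree $\nu$ and replacing $z$ by $J^\tp z$, we get
\begin{equation}\label{eq:taylor}
  F_\nu(\tau,z,\gamma W)=\rho(\diag(1,J))F_\nu(\tau,J^\tp z,W).
\end{equation}
Let $V'$ be the space of $V$-valued homogeneous polynomials of degree $\nu$ in
$z$, with the action
\[
  (\rho'(J)P)(z)=\rho(\diag(1,J))P(J^\tp z)
\]
of $\GL_{n-1}(\CC)$.  Then $\det^{-k}\otimes\rho'$ is polynomial.  Choose
$\tau_0$ such that the function $F'(W)=F_\nu(\tau_0,\cdot\,,W)$ is not
identically zero.  By \eqref{eq:taylor}, $F'$ is a Siegel modular form of
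degree $n-1$, type $\rho'$ and weight at least $k$.  Its $S$-th Fourier
coefficient is the term of degree $\nu$ in $\phi_S(\tau_0,z)$.  The induction
hypothesis now provides $S>0$ such that $d(S)$ is an odd prime and
$\phi_S\ne0$.  Fix this $S$.

Next we extract a scalar-valued Jacobi form from $\phi_S$.  Write
$V=\bigoplus_{j\ge k}V_j$, where $\diag(y,1_{n-1})$ acts on $V_j$ by $y^j$.
Let $\kappa\ge k$ be the least $j$ for which $\phi_S$ has a nonzero component
in $V_j$.  The Jacobi group $\SL_2(\Z)\ltimes(\Z^{n-1})^2$ acts through
elements of $\Spg_{2n}(\Z)$ whose automorphy factors have the shape
\begin{equation}\label{eq:factor}
  \begin{pmatrix}y&x^\tp\\0&1_{n-1}\end{pmatrix},\qquad x\in\CC^{n-1},
\end{equation}
where $y$ is the usual automorphy factor at $\tau$ of the component in
$\SL_2(\Z)$.  Conjugation by $\diag(y,1_{n-1})$ multiplies the matrix
$\left(\begin{smallmatrix}0&x^\tp\\0&0\end{smallmatrix}\right)$ by $y$, so this
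element of the Lie algebra maps $V_j$ into $V_{j+1}$.  Consequently
\eqref{eq:factor} preserves each space $\bigoplus_{j\ge j_0}V_j$, and it acts
by the scalar $y^\kappa$ on
\[
  \bigoplus_{j\ge\kappa}V_j\Big/\bigoplus_{j>\kappa}V_j .
\]
Every coordinate of the $V_\kappa$-component of $\phi_S$ is therefore a
scalar-valued Jacobi form of weight $\kappa$ and index $S$.  Let $\phi$ be a
nonzero one.

Proposition~\ref{prop:jacobi} applies to $\phi$.  By \eqref{eq:FJ}, each
coefficient $c(t,r)$ of $\phi$ is a coordinate of $a_F(T)$, where
$T=\left(\begin{smallmatrix}t&r^\tp/2\\r/2&S\end{smallmatrix}\right)$, and
$d(T)=L(t-Q(r))$ by \eqref{eq:disc}.  Hence a positive proportion of the primes
occur as $d(T)$ with $a_F(T)\ne0$.  This completes the induction and the proof
of Theorem~\ref{thm:siegel}.

\end{document}
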